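# Near-optimal subset spanners and light Steiner spanners in minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every set of terminals in an edge-weighted $K_h$-minor-free graph has a subset $(1+\varepsilon)$-spanner of lightness $O(h^3\log^{3/2}h\cdot\varepsilon^{-2}\log(2/\varepsilon))$. For every fixed $h\ge6$ this is optimal up to the factor $\log(2/\varepsilon)$. It also improves the bound $O(\varepsilon^{-4})$ for planar graphs. We then construct a subgraph of constant lightness that preserves, within a factor $1+\varepsilon$, the Steiner tree cost of every subset of the terminals. These results give a faster approximation scheme for Subset TSP, and deterministic efficient approximation schemes for Steiner Tree and Steiner Forest, in minor-free graphs. The spanner constructions use only the fact that all minors of the input are sparse.

## 1. Introduction

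Let $G$ be a connected graph with positive edge weights $w$, and let $T\subseteq V(G)$ be a set of terminals. Write $\mathrm{st}_G(S)$ for the minimum weight of a tree in $G$ containing $S$. A *subset $(1+\varepsilon)$-spanner* is a subgraph $H$ with $d_H(s,t)\le(1+\varepsilon)d_G(s,t)$ for all $s,t\in T$. Its *lightness* is $w(H)/\mathrm{st}_G(T)$.

### Previous results

Le [14] gave the first PTAS for Subset TSP in $K_h$-minor-free graphs, using a subset spanner of logarithmic lightness. Cohen-Addad, Filtser, Klein and Le [6] removed the logarithm using the Robertson–Seymour structure theorem. The table lists these bounds and the running times they yield.

| Graphs | Lightness | Time for Subset TSP | Source |
|---|---|---|---|
| planar | $O(\varepsilon^{-4})$ | $2^{O(\varepsilon^{-5})}n^{O(1)}$ | Klein [12] |
| $K_h$-minor-free | $O_h(\mathrm{poly}(1/\varepsilon)\log\lvert T\rvert)$ | $n^{O_h(\mathrm{poly}(1/\varepsilon))}$ | [14] |
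| $K_h$-minor-free | $O_h(\mathrm{poly}(1/\varepsilon))$ | $2^{O_h(\mathrm{poly}(1/\varepsilon))}n^{O(1)}$ | [6] |
| $K_h$-minor-free | $\tilde O(h^3\varepsilon^{-2})$ | $2^{\tilde O_h(\varepsilon^{-3})}n^{O(1)}$ | this paper |

For the special case $T=V(G)$, Le and Solomon [16] proved an upper bound of $\tilde O(h/\varepsilon+\varepsilon^{-2})$. They also proved a lower bound of $\Omega(h/\varepsilon+\varepsilon^{-2})$ for every fixed $h\ge6$.

In planar graphs, approximation schemes are known for Steiner Tree [4] and Steiner Forest [1]. For Steiner Tree in minor-free graphs, Cohen-Addad [5] gave a quasi-polynomial scheme. Le [15] recently gave a randomized PTAS by embedding into treewidth $O_h(\log n/\varepsilon)$, so its exponent of $n$ grows with $1/\varepsilon$. We know of no earlier efficient PTAS for Steiner Tree, and no earlier PTAS for Steiner Forest, in minor-free graphs.

### New results

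Let $h\ge4$. Fix an integer $\rho=O(h\sqrt{\log h})$ such that every simple $K_h$-minor-free graph on $m$ vertices has at most $\rho m$ edges [13]. Throughout, $G$ is $K_h$-minor-free, $0<\varepsilon<1$, and $n$ is the input size.

**Theorem 1.** In time polynomial in $n$, $h$ and $1/\varepsilon$, one can compute a subset $(1+\varepsilon)$-spanner for $T$ of lightness
$$O\big(\rho^3\,\varepsilon^{-2}\log(2/\varepsilon)\big).$$

By the lower bound of [16], the exponent of $\varepsilon$ is optimal for $h\ge6$. The next theorem replaces pairs of terminals by arbitrary subsets.

**Theorem 2.** In time $h^{2^{O(1/\varepsilon)}}n^{O(1)}$, one can compute a subgraph $H$ with $w(H)\le h^{2^{O(1/\varepsilon)}}\,\mathrm{st}_G(T)$ and
$$\mathrm{st}_H(S)\le(1+\varepsilon)\,\mathrm{st}_G(S)\qquad\text{for every }S\subseteq T.$$

**Theorem 3.** For fixed $h$, there are deterministic $(1+\varepsilon)$-approximation algorithms on $K_h$-minor-free graphs for:

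1. Subset TSP, in time $2^{O_h(\varepsilon^{-3}\log(2/\varepsilon))}n^{O(1)}$;
2. Steiner Tree and Steiner Forest, in time $f_h(\varepsilon)\,n^{O(1)}$, where $f_h$ is triply exponential in $1/\varepsilon$.

### Method and attribution

As in [14], we first treat one distance scale and then combine the scales. There are three ingredients.

* **A closure.** Any family of disjoint short geodesics extends to a family of at most twice as many connected subgraphs, such that every other vertex sees few of them. This adapts the projection closure of Drange et al. [9] to weighted graphs. The analysis uses Clarkson–Shor style sampling.
* **A crossing lemma.** Given shortest paths among $m$ terminals, we can select $O(\varepsilon m)$ of them that meet all but $O_h(m/\varepsilon)$ of the others. This follows the standard probabilistic proof of the crossing lemma of Ajtai–Chvátal–Newborn–Szemerédi and Leighton. Taking the closure of only the selected paths saves a factor $1/\varepsilon$.
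* **A multiscale decomposition.** We repeatedly simplify a Steiner tree and charge each scale to the weight saved. Potential arguments of this kind for pairs are due to Chechik and Wulff-Nilsen and to Borradaile, Le and Wulff-Nilsen; see [14, 16]. Our version also handles sets of terminals.

### Conventions

The accuracy parameter $\delta$ always lies in $(0,1/2]$. We break ties between shortest paths by a lexicographic perturbation, so subpaths of chosen shortest paths are also chosen shortest paths.

An *$r$-net* of a connected graph $F$ is a set of at most $1+2w(F)/r$ vertices that is within $F$-distance $r$ of every vertex. To find one, walk around a doubled spanning tree. Select the first vertex, and select another whenever more than $r$ has been travelled since the last selection.

## 2. Connecting to a shortest path

The following constructions are Klein's [12]; see also [14]. We bound their weight by the telescoping sum familiar from shallow-light trees.

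**Lemma 4.** Let $P$ be a shortest path in a graph $F$.

(a) For any vertex $v$, there is a subgraph $C\subseteq F$ of weight at most $5d_F(v,P)/\delta$ such that $d_{C\cup P}(v,y)\le(1+\delta)d_F(v,y)$ for all $y\in P$.

(b) Let $Q$ be a path in $F$ with $w(Q)\le\ell$ and $d_F(P,Q)\le\ell$. There is a subgraph $C\subseteq F$ of weight $O(\ell/\delta^2)$ such that $d_{C\cup P\cup Q}(x,y)\le(1+4\delta)d_F(x,y)$ for all $x\in Q$ and $y\in P$.

*Proof.* (a) Let $y_0$ be a vertex of $P$ nearest to $v$, and put $R=d_F(v,y_0)$. Moving in one direction along $P$, let $y_i$ be the first vertex after $y_{i-1}$ with
$$(1+\delta)d_F(v,y_i)<d_F(v,y_{i-1})+d_P(y_{i-1},y_i).$$
Let $y_q$ be the last vertex selected. Summing, and using that $P$ is a shortest path, gives
$$\delta\sum_{i=1}^q d_F(v,y_i)\le R-d_F(v,y_q)+d_P(y_0,y_q)\le2R.$$
Do the same in the other direction. Let $C$ consist of shortest paths from $v$ to all selected vertices. Its weight is at most $R+4R/\delta$. The selection rule gives the stretch bound at the unselected vertices.

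(b) Let $x_0$ be the first vertex of $Q$. Let $x_i$ be the first vertex after $x_{i-1}$ with $d_Q(x_{i-1},x_i)>\delta\, d_F(x_i,P)$. Then $\sum_{i\ge0}d_F(x_i,P)\le2\ell+\ell/\delta$. Applying (a) to every $x_i$ therefore costs $O(\ell/\delta^2)$.

Given $x\in Q$ and $y\in P$, let $x_i$ be the last selected vertex at or before $x$. Then $a:=d_Q(x_i,x)\le\delta\, d_F(x,y)$. The route through $x_i$ has length at most
$$a+(1+\delta)(a+d_F(x,y))\le(1+4\delta)d_F(x,y).\qquad\blacksquare$$

## 3. The closure

Fix $L>0$. Given vertex-disjoint connected subgraphs $A_1,\dots,A_N$ of $G$, we use the following terms.

* A vertex is *free* if it lies in no $A_i$.
* A free vertex $v$ *sees* $A_i$ if some path of length at most $2L$ from $v$ to $A_i$ has all vertices free except the last.
* A *hop* is a path of length at most $L$ whose ends are not free and whose internal vertices are free.
* The *hop graph* $\Lambda$ has vertex set $\{1,\dots,N\}$. Distinct $i,j$ are adjacent if a hop joins $A_i$ to $A_j$.

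Put $G_i=G-\bigcup_{j<i}V(A_j)$.

**Lemma 5.** Let $A_1,\dots,A_{N_0}$ be vertex-disjoint shortest paths of $G$, each of length at most $L$. Single vertices are allowed. In polynomial time, one can extend this list to vertex-disjoint connected subgraphs $A_1,\dots,A_N$ with $N\le2N_0$, and find a subgraph $H_0\supseteq\bigcup_i A_i$, such that:

1. Each $A_i$ is a union of at most $2\rho$ paths, called *legs*, that start at a common root. Each leg has length at most $2L$ and is a shortest path in $G_i$.
2. Every free vertex sees fewer than $2\rho$ of the $A_i$.
3. Every set $I$ of vertices of $\Lambda$ spans at most $8\rho^2|I|$ edges.
4. We have $w(H_0)=O(\rho^4N_0L/\delta^2)$. If a path $R$ of length at most $L$ has non-free ends $x,y$, then $d_{H_0}(x,y)\le(1+4\delta)w(R)$.

*Proof.* Each initial path is a single leg, rooted at one end. While some free vertex $v$ sees $2\rho$ of the current subgraphs, do the following. Choose a witnessing path to each of these $2\rho$ subgraphs. Join $v$ to the last free vertex of each witnessing path by a shortest path in the graph induced by the free vertices. Append the union of these $2\rho$ paths to the list.

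Each new subgraph is adjacent to $2\rho$ earlier ones. Contracting all the subgraphs and deleting the free vertices therefore gives $2\rho(N-N_0)\le\rho N$. So the process stops with $N\le2N_0$, and properties 1 and 2 hold.

*Property 3.* Sample each index of $I$ independently with probability $p=1/(2\rho)$. Consider the graph induced by the free vertices and the vertices of the sampled subgraphs. In it, grow a shortest-path forest rooted at all vertices of the sampled subgraphs. The *cell* of a sampled index $i$ consists of the vertices whose root is in $A_i$. The cells are disjoint and connected. Hence the expected number of adjacent pairs of cells is at most $\rho p|I|$.

Fix an edge $ij$ of $\Lambda[I]$ and a hop witnessing it. If the hop is a single edge, the two cells are adjacent whenever $i$ and $j$ are sampled.

Otherwise, fix an internal vertex $v$ of the hop. With probability at least $p^2(1-p)^{2\rho}\ge p^2/4$, both $i$ and $j$ are sampled and no other subgraph seen by $v$ is sampled. Suppose this happens, and let $z$ be any internal vertex of the hop. The forest path from $z$ to its root has length at most $L$, and all its vertices except the last are free. Also, $v$ reaches $z$ along the hop within distance $L$. So $v$ sees the subgraph containing this root, and $z$ lies in cell $i$ or cell $j$. These two cells thus cover the hop and are adjacent.

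It follows that $|E(\Lambda[I])|\,p^2/4\le\rho p|I|$, which is property 3.

*Property 4.* Start with $H_0=\bigcup_i A_i$. Consider every pair $i\le j$ with $i=j$ or $ij\in E(\Lambda)$, every leg $P$ of $A_i$, and every leg $Q$ of $A_j$. The two roots are at distance at most $5L$ in $G_i$. Add the subgraph of Lemma 4(b) for $F=G_i$ and $\ell=5L$. There are $O(\rho^4N_0)$ such pairs of legs, which gives the weight bound.

A hop between $A_i$ and $A_j$, with $i\le j$, lies in $G_i$. So $H_0$ joins its ends by a path at most $1+4\delta$ times as long. The path $R$ is a concatenation of hops, and the claim follows. ∎

## 4. A single scale

Let $X$ be a set of $m$ vertices. A *demand* is an unordered pair $st$ of distinct vertices of $X$, and $P_{st}$ is its chosen shortest path. Two demands *cross* if they have four distinct ends and their paths share a vertex.

**Lemma 6.** In any set of $q\ge4\rho m$ demands, some demand crosses at least $q^2/(8\rho^2m^2)$ others.

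*Proof.* We first show that a bipartite graph $B$ of pairwise non-crossing demands has at most $\rho|V(B)|$ edges. By repeatedly deleting vertices of degree at most one, we may assume that $B$ has minimum degree at least two. It then suffices to show that $B$ is a minor of $G$.

For $z\in V(G)$, the demands of $B$ whose paths contain $z$ pairwise share an end. As $B$ is bipartite, they form a star. If there are at least two of them, assign $z$ to the centre of this star. Let $C_s$ be the set of vertices assigned to $s$. These sets are disjoint, and $s\in C_s$.

If $z\in C_s$, then two demand paths starting at $s$ contain $z$. Both contain the chosen shortest $s$–$z$ path, so that path lies in $C_s$. Thus $C_s$ is connected.

Every vertex of $P_{st}$ lies in $C_s\cup C_t$ or on no other demand path. So $P_{st}$ contains a $C_s$–$C_t$ path whose internal vertices are unassigned and on no other demand path. This exhibits $B$ as a minor of $G$.

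Now suppose the $q$ given demands contain $c$ crossing pairs. Put $p=2\rho m/q\le1/2$. Independently colour each vertex of $X$ red with probability $p$ and blue with probability $p$, and otherwise discard it. Keep the red–blue demands, and delete one demand from each surviving crossing pair. Taking expectations in the bound above gives
$$2p^2q-4p^4c\le2\rho pm=p^2q.$$
Hence $2c/q\ge1/(2p^2)=q^2/(8\rho^2m^2)$. ∎

**Proposition 7.** Given $X$ and $L$, one can find in polynomial time a subgraph $H$ of weight $O(\rho^3|X|L/\delta)$ such that $d_H(s,t)\le(1+4\delta)d_G(s,t)$ for all $s,t\in X$ with $d_G(s,t)\le L$.

In the terminology of [14], this is a spanner oracle of weak sparsity $O(\rho^3/\delta)$.

*Proof.* Start with all demands of length at most $L$, and put $\theta=4\rho^3m/\delta$. While more than $\theta$ demands remain, select one as in Lemma 6. Remove it and every demand whose path meets its path. The selected paths are vertex-disjoint. Let $N_0$ be their number.

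If a step reduces the number of demands from $q$ to $q'>0$, then
$$\frac1{q'}-\frac1q\ge\frac{q-q'}{q^2}\ge\frac1{8\rho^2m^2}.$$
More than $\theta$ demands remain before the last step, so $N_0-1\le8\rho^2m^2/\theta=2\delta m/\rho$. If $N_0\ge1$, then $m^2>\theta$, and so $\delta m/\rho>1$. In all cases, $N_0\le3\delta m/\rho$.

Apply Lemma 5 to the selected paths. Let $H$ be the union of three parts.

* The paths of the remaining demands. They weigh at most $\theta L$.
* The subgraph $H_0$. It weighs $O(\rho^4N_0L/\delta^2)=O(\rho^3mL/\delta)$.
* For every free $s\in X$, every $A_i$ seen by $s$, and every leg $P$ of $A_i$, the subgraph of Lemma 4(a) for $s$ and $P$ in $G_i$. Since $d_{G_i}(s,P)\le4L$, these weigh $O(\rho^2mL/\delta)$ in total.

Consider a removed demand $st$. Its path meets a selected path. Let $x$ and $y$ be the first and last non-free vertices of $P_{st}$. Lemma 5(4) approximates the subpath from $x$ to $y$. If $s\ne x$ and $x\in A_i$, then $s$ sees $A_i$, and the subpath from $s$ to $x$ lies in $G_i$. The third part of $H$ approximates this subpath within $1+\delta$. The subpath from $y$ to $t$ is symmetric. ∎

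**Proposition 8.** Given $X$, $L$ and an integer $k\ge2$, one can find in time $(\rho/\delta)^{O(k)}n^{O(1)}$ a subgraph $H$ of weight $(\rho/\delta)^{O(k)}|X|L$ with the following property. If $S\subseteq X$, $|S|\le k$ and $\mathrm{st}_G(S)\le L$, then
$$\mathrm{st}_H(S)\le\mathrm{st}_G(S)+8k\delta L.$$

*Proof.* Apply Lemma 5 to the single vertices of $X$. Choose a $\delta L$-net in each $A_i$, and call its $O(\rho/\delta)$ vertices *portals*. By property 3, we can order the vertices of $\Lambda$ so that each has at most $16\rho^2$ later neighbours. Let $\Pi_i$ consist of the portals of $A_i$ and of its later neighbours. Then $|\Pi_i|=O(\rho^3/\delta)$.

Start with $H_0$. For every $i$ and every $R\subseteq\Pi_i$ with $|R|\le k$ and $\mathrm{st}_G(R)\le(k+1)L$, add an optimal Steiner tree for $R$. Each tree can be found in time $3^kn^{O(1)}$ [10]. This gives the weight and time bounds.

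Let $Z$ be an optimal tree for $S$, where we may assume $|S|\ge2$. Its leaves lie in $S$. Split $Z$ at all its non-free vertices. This gives edge-disjoint subtrees whose leaves are not free and whose internal vertices are free. If they have $q_1,q_2,\dots$ leaves, then
$$\sum_j(q_j-2)=\sum_{v\in Z\text{ free}}(\deg_Zv-2)\le k-2.$$
So every $q_j$ is at most $k$, and the subtrees with at least three leaves have at most $3k$ leaves in total.

The subtrees with two leaves are hops. Replacing them by paths in $H_0$ adds at most $4\delta L$ in total.

Consider a subtree $Z'$ with $q\ge3$ leaves. Any two of its leaves are joined by a hop, so the subgraphs containing its leaves form a clique in $\Lambda$. Move each leaf to a nearest portal of its own subgraph. The resulting set $R$ lies in $\Pi_i$, where $i$ is the first vertex of the clique in our order. Moreover,
$$\mathrm{st}_G(R)\le w(Z')+q\delta L\le(k+1)L.$$
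Thus $H$ connects the leaves of $Z'$ at cost at most $w(Z')+2q\delta L$.

The union of all replacements connects $S$. The added cost is at most $4\delta L+6k\delta L\le8k\delta L$. ∎

## 5. Combining the scales

This section does not use minor-freeness.

An *$L$-window* is a tree $W\subseteq G$ of weight at most $81L$ with two marked vertices $u,v$. Its *spine* is its $u$–$v$ path. Its *excess* is
$$\mathrm{ex}(W)=w(W)-d_G(u,v).$$
The window is *flat* if $\mathrm{ex}(W)\le\delta L$, and *bent* otherwise.

**Lemma 9.** Let $W$ be an $L$-window with excess $e$.

(a) Every nonempty $S\subseteq V(W)$ satisfies $\mathrm{st}_W(S)\le\mathrm{st}_G(S)+4e$.

(b) If $W$ is bent, one can find a subgraph $C$ of weight $O(e/\delta^2)$ such that $d_{W\cup C}(x,y)\le d_G(x,y)+9\delta L$ for all $x,y\in W$.

*Proof.* The edges off the spine weigh at most $e$ in total. For $x,y$ on the spine, put $g(x,y)=d_W(x,y)-d_G(x,y)$. By the triangle inequality, $g$ does not decrease when the interval between $x$ and $y$ is enlarged. In particular, $0\le g(x,y)\le g(u,v)\le e$.

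(a) Project $S$ onto the spine. Let $x,y\in S$ have the extreme projections $x',y'$. Then
$$\mathrm{st}_W(S)\le d_W(x',y')+e\le d_G(x',y')+2e\le d_G(x,y)+4e,$$
and $d_G(x,y)\le\mathrm{st}_G(S)$.

(b) Let $Z_1$ be a $\delta L$-net of the spine. Take a $\delta L$-net of the tree obtained by contracting the spine, and let $Z_2$ be this net without the contracted vertex. Every vertex of $W$ is within $W$-distance $2\delta L$ of $Z=Z_1\cup Z_2$. Since $\delta L<e\le81L$, we have $|Z_2|=O(e/(\delta L))$ and $|Z|=O(1/\delta)$.

Add a shortest path from each vertex of $Z_2$ to each vertex of $Z$.

Next, for each $x\in Z_1$, scan the later vertices $y\in Z_1$ along the spine. The integer $\lfloor g(x,y)/(\delta L)\rfloor$ is nondecreasing and takes $O(e/(\delta L))$ values. For each value, add a shortest path from $x$ to the first $y$ attaining it. A later $y'$ with the same value is then reached at cost
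$$d_G(x,y)+d_W(y,y')=d_G(x,y')+g(x,y')-g(x,y)\le d_G(x,y')+\delta L.$$

We have added $O(e/(\delta^2L))$ paths, each of length at most $81L$. Pairs in $Z$ have additive error at most $\delta L$. Moving the two ends of an arbitrary pair to $Z$ adds at most $8\delta L$. ∎

We need a simple form of the known fact that graphs with many branch vertices have spanning trees with many leaves.

**Lemma 10.** A connected simple graph with $b$ vertices of degree at least three has a spanning tree with at least $b/7$ leaves. Such a tree can be found in polynomial time.

*Proof.* Take a maximal set of vertices of degree at least three whose pairwise unweighted distances are at least three. Grow a breadth-first forest from this set to depth two. The forest covers all $b$ vertices.

Each root keeps all its neighbours. So a component with $a$ vertices and $l$ leaves has $l\ge3$ and $a\le2l+1\le7(l-2)$.

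Extend the forest to a spanning tree. Every nontrivial tree has $2+\sum_v\max(\deg v-2,0)$ leaves. Hence the spanning tree has at least $\sum(l-2)\ge b/7$ leaves, where the sum is over the components of the forest. ∎

The next lemma is the simplification step.

**Lemma 11.** Let $\tau\subseteq G$ be a tree whose edges have length at most $L$. In polynomial time one can find a subgraph $C\subseteq G$, a tree $\tau'\subseteq\tau\cup C$, a set $X\subseteq V(\tau)$, and a family $\mathcal W$ of $L$-windows in $\tau$, such that $\Delta:=w(\tau)-w(\tau')\ge0$ and:

1. Every vertex of $\tau$ is within distance $81L$ of $\tau'$ in $\tau\cup C$.
2. We have $w(C)=O(\Delta/\delta)$, $\;L|X|=O(\Delta/\delta+L)$, and $\sum_{W\in\mathcal W\text{ bent}}\mathrm{ex}(W)\le3\Delta$.
3. If $S\subseteq V(\tau)$ has diameter at most $2L$ in $G$, then either $S$ lies in one window of $\mathcal W$, or every vertex of $S$ is within $\tau$-distance $\delta L$ of $X$.

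*Proof.* If $w(\tau)\le54L$, let $\tau'$ be one vertex of $\tau$, let $X$ be a $\delta L$-net of $\tau$, and let $C$ and $\mathcal W$ be empty. Assume from now on that $w(\tau)>54L$.

*Pieces.* We partition the edges of $\tau$ into subtrees, called *pieces*, with weights in $[9L,27L]$. Root the tree. While it weighs more than $27L$, take a deepest vertex whose subtree weighs at least $9L$. Each branch below this vertex weighs less than $10L$, so some union of these branches has weight in $[9L,18L]$. Split this union off as a piece, keeping the vertex in the tree. The final remainder is the last piece. There are at least three pieces.

A *joint* is a vertex lying in more than one piece. The incidence graph $\mathcal I$ of pieces and joints is a tree, and all its leaves are pieces. Let $\lambda$ be the number of these *leaf pieces*.

Let $\Gamma$ be the graph on the pieces in which two pieces are adjacent if their distance in $G$ is at most $2L$. It is connected. Let $b$ be its number of vertices of degree at least three.

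*The windows and the set $X$.* Call a piece *special* if it is a leaf piece or has degree at least three in $\Gamma$. Any other piece has exactly two joints, each shared with exactly one other piece. These two pieces are its only neighbours in $\Gamma$.

The non-special pieces therefore form maximal chains, each running between two special pieces. Since $\mathcal I$ is a tree, the chains are the edges of a forest on the special pieces. So there are at most $\lambda+b$ chains.

Call a piece *good* if it lies in a chain and is neither first nor last in it. At most $3(\lambda+b)$ pieces are not good. Let $X$ be the union of $\delta L$-nets of those pieces. Then
$$|X|=O((\lambda+b)/\delta).\tag{1}$$

For each good piece, put into $\mathcal W$ the union of that piece and its two neighbours, with the two outer joints marked. This window meets the other pieces only at its marked vertices.

If a set $S$ as in property 3 meets a good piece, then by the definition of $\Gamma$ it lies in that piece's window. Otherwise all its vertices are within $\delta L$ of $X$. This proves property 3.

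*Three candidates for $\tau'$.* In each case below we construct a connected subgraph and take a spanning tree of it.

**Prune.** Delete all leaf pieces, keeping their joints, and let $C$ be empty. This saves weight at least $9L\lambda$.

**Rewire.** Let $D$ be the set of leaves of a spanning tree of $\Gamma$ given by Lemma 10, so $|D|\ge b/7$. The graph $\Gamma-D$ is nonempty and connected, and contains a neighbour of every piece in $D$. Keep only the pieces outside $D$. The number of components of their union is at most
$$1+\sum_{Q\in D}(\deg_{\mathcal I}Q-1)\le1+|D|+\lambda,$$
by the leaf-counting formula for $\mathcal I$. As $\Gamma-D$ is connected, we can reconnect the components with at most $|D|+\lambda$ paths of length at most $2L$. This saves at least
$$9L|D|-2L(|D|+\lambda)=7L|D|-2L\lambda.$$
Let $C$ contain the reconnecting paths. Also put into $C$, but not into the candidate, a path of length at most $2L$ from each piece of $D$ to a retained piece. Then $w(C)\le2L(2|D|+\lambda)$.

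**Straighten.** Colour each window by the position, modulo 3, of its middle piece in its chain. Windows of the same colour share no piece. Choose the colour whose bent windows have the largest total excess. Replace each of these bent windows by a shortest path between its marked vertices, and let $C$ consist of the new paths. The result is connected.

The saving is at least the total excess of the replaced windows. This is at least one third of the total excess of all bent windows. The path replacing $W$ has length at most $81L\le81\,\mathrm{ex}(W)/\delta$. So $w(C)$ is at most $81/\delta$ times the saving.

*Choice.* Each candidate satisfies property 1. Choose the lightest one, together with its $C$. Then $\Delta$ is at least each of the three savings, so
$$9L\lambda\le\Delta,\qquad Lb\le7L|D|\le\tfrac{11}{9}\Delta,\qquad\sum_{W\text{ bent}}\mathrm{ex}(W)\le3\Delta.$$
With (1) and the bounds on $w(C)$, these inequalities give property 2. ∎

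### Preprocessing and scales

Assume $|T|\ge2$. Compute a tree $\tau_0$ containing $T$ of weight $M\le2\,\mathrm{st}_G(T)$ by the minimum spanning tree heuristic. Delete all edges longer than $M$ and keep the component containing $T$. Subdivide each remaining edge into $|T|$ equal parts.

These operations preserve $K_h$-minor-freeness and all values $\mathrm{st}_G(S)$ for $S\subseteq T$. From now on $G$ denotes the resulting graph. Its edges have length at most $M/|T|$. At the end, we keep an original edge only if all its parts were selected. This loses nothing, because a minimal tree connecting terminals uses all parts of an edge or none.

The *scales* are the numbers $L=2^{-j}M$, for integers $j\ge0$, that are at least the minimum distance between two terminals. There are polynomially many scales. Every $S\subseteq T$ with $|S|\ge2$ has a scale $L$ with $L/2<\mathrm{st}_G(S)\le L$. Put $J=\lceil\log_2(82/\delta)\rceil$.

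**Proposition 12.** In polynomial time one can find a subgraph $U$ containing $T$ and, for each scale $L$, a set $X_L\subseteq V(U)$ and a family $\mathcal W_L$ of $L$-windows in $U$, with the following properties.

(a) We have
$$w(U)=O(JM/\delta),\qquad\sum_LL|X_L|=O(JM/\delta),\qquad\sum_L\ \sum_{W\in\mathcal W_L\text{ bent}}\mathrm{ex}(W)\le3JM.$$

(b) Let $S\subseteq T$ have diameter at most $L$ in $G$. Then either $d_U(s,X_L)\le2\delta L$ for all $s\in S$, or some $W\in\mathcal W_L$ satisfies $d_U(s,W)\le\delta L$ for all $s\in S$.

*Proof.* For $L<M/|T|$, take $X_L=T$ and $\mathcal W_L=\emptyset$. These scales satisfy (b) and contribute at most $2M$ to $\sum_LL|X_L|$.

Divide the other scales $2^{-j}M$ into $J$ classes according to $j\bmod J$. Process each class separately, in increasing order of $L$, starting with $\tau=\tau_0$. At scale $L$, apply Lemma 11 to obtain $X_L$ and $\mathcal W_L$, and replace $\tau$ by $\tau'$. Let $U$ be the union of $\tau_0$ and all the subgraphs $C$. It contains every tree that occurs.

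Within one class, the savings $\Delta$ sum to at most $M$. Also, $\sum_LL\le2M$. So Lemma 11(2) gives (a).

When scale $L$ is processed, every terminal is within $U$-distance $\delta L$ of the current tree. This holds at the start of each class. It is preserved by Lemma 11(1), since $\delta L+81L\le\delta\,2^JL$.

To prove (b), move each vertex of $S$ to a vertex of the current tree that is nearest in $U$. The resulting set has diameter at most $L+2\delta L\le2L$. Now apply Lemma 11(3). ∎

## 6. Proofs of the spanner theorems

### Proof of Theorem 1

Apply Proposition 12 with $\delta=\varepsilon/40$. Let $H$ be the union of:

* the subgraph $U$;
* for each scale $L$, the subgraph of Proposition 7 for $X_L$ with length bound $3L$;
* for each bent window, the subgraph of Lemma 9(b).

By Proposition 12(a),
$$w(H)=O\Big(\frac{JM}{\delta}+\frac{\rho^3}{\delta}\cdot\frac{JM}{\delta}+\frac{JM}{\delta^2}\Big)=O\big(\rho^3\varepsilon^{-2}\log(2/\varepsilon)\big)\,\mathrm{st}_G(T).$$

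Let $s,t$ be distinct terminals, and choose the scale with $L/2<d_G(s,t)\le L$. By Proposition 12(b), there are vertices $s',t'$ within $U$-distance $2\delta L$ of $s,t$ that both lie in $X_L$ or both lie in one window of $\mathcal W_L$. They satisfy
$$d_G(s',t')\le d_G(s,t)+4\delta L\le3L.$$

The error $d_H(s',t')-d_G(s',t')$ is at most $12\delta L$ if they lie in $X_L$, by Proposition 7. By Lemma 9, it is at most $4\delta L$ in a flat window and at most $9\delta L$ in a bent window. Therefore
$$d_H(s,t)\le d_G(s,t)+20\delta L\le(1+\varepsilon)d_G(s,t).$$

All steps take polynomial time. They are deterministic, since sampling is used only in the analysis. ∎

### Proof of Theorem 2

We use the theorem on restricted Steiner trees; see Borchers and Du [3]. For every integer $r\ge1$ and vertex set $S$, there are sets $S_1,S_2,\ldots\subseteq S$, each of size at most $2^r$, that form a connected hypergraph on $S$ and satisfy
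$$\sum_i\mathrm{st}_G(S_i)\le(1+1/r)\,\mathrm{st}_G(S).$$
Put $k=2^{\lceil3/\varepsilon\rceil}$. Since $(1+\varepsilon/3)^2\le1+\varepsilon$, it suffices to preserve the costs of all sets of at most $k$ terminals within a factor $1+\varepsilon/3$.

Apply Proposition 12 with $\delta=\varepsilon/(120k)$. Let $Y_L$ consist of $X_L$ and a $\delta L$-net of every bent window of $\mathcal W_L$. A bent window $W$ contributes $O(1/\delta)$ vertices and has $L<\mathrm{ex}(W)/\delta$. Hence
$$\sum_LL|Y_L|=O(JM/\delta^2).$$

Let $H$ be the union of $U$ and, for each scale $L$, the subgraph of Proposition 8 for $Y_L$ with length bound $2L$. Then
$$w(H)\le(\rho/\delta)^{O(k)}M\le h^{2^{O(1/\varepsilon)}}\mathrm{st}_G(T),$$
and the running time is as claimed.

Let $S\subseteq T$ with $2\le|S|\le k$, and choose the scale with $L/2<\mathrm{st}_G(S)\le L$. By Proposition 12(b), we can move each vertex of $S$ by at most $2\delta L$ in $U$ so that the resulting set $S'$ lies in $Y_L$ or in one flat window. We have
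$$\mathrm{st}_G(S')\le\mathrm{st}_G(S)+2k\delta L\le2L.$$
Proposition 8 in the first case, and Lemma 9(a) in the second, give $\mathrm{st}_H(S')\le\mathrm{st}_G(S')+16k\delta L$. Consequently,
$$\mathrm{st}_H(S)\le\mathrm{st}_G(S)+20k\delta L\le(1+\varepsilon/3)\,\mathrm{st}_G(S).\qquad\blacksquare$$

## 7. The approximation schemes

Subset TSP asks for a shortest closed walk through all terminals. Steiner Forest asks for a lightest subgraph connecting each of a given set of vertex pairs. Steiner Tree is a special case of Steiner Forest.

We follow Klein's contraction framework and use these published results.

* **Contraction decomposition [8].** For fixed $h$ and any integer $q\ge2$, the edges of a $K_h$-minor-free graph can be partitioned in polynomial time into $q$ classes such that contracting any one class gives treewidth $O_h(q)$.
* **Bounded treewidth.** In graphs of treewidth $t$, Subset TSP can be solved in time $2^{O(t)}n^{O(1)}$ ([14], using [2]). Steiner Forest can be $(1+\varepsilon)$-approximated in time $2^{O((t^2/\varepsilon)\log(t/\varepsilon))}n^{O(1)}$ [11]. A tree decomposition of width $O(t)$ can be found in time $2^{O(t)}n^{O(1)}$; see [7].
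* **Prize-collecting clustering [1].** Given a Steiner Forest instance in any graph, one can compute in polynomial time a partition of the pairs into sets $\mathcal D_i$, and trees $\tau_i$ containing the ends of the pairs in $\mathcal D_i$, such that
$$\sum_iw(\tau_i)\le(4/\varepsilon+2)\mathrm{OPT},\qquad\sum_i\mathrm{OPT}(\mathcal D_i)\le(1+\varepsilon)\mathrm{OPT}.$$

### Proof of Theorem 3

We first find a subgraph $H$ of weight at most $\kappa\cdot\mathrm{OPT}$ that contains a solution of cost $(1+O(\varepsilon))\mathrm{OPT}$.

For Subset TSP, use Theorem 1. Since $\mathrm{st}_G(T)\le\mathrm{OPT}$, we get $\kappa=O_h(\varepsilon^{-2}\log(2/\varepsilon))$.

For Steiner Forest, apply the clustering. For each $i$, apply Theorem 2 to the ends of the pairs in $\mathcal D_i$, obtaining a subgraph $H_i$. Each component of an optimal forest for $\mathcal D_i$ can be replaced, within a factor $1+\varepsilon$, by a tree in $H_i$ containing the same terminals. So $H=\bigcup_iH_i$ contains a solution of cost at most $(1+\varepsilon)^2\mathrm{OPT}$. The bound on $\sum_iw(\tau_i)$ gives $\kappa=h^{2^{O(1/\varepsilon)}}$.

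Now apply contraction decomposition to $H$ with $q=\lceil\kappa/\varepsilon\rceil+1$. The lightest class $F$ has weight at most $\varepsilon\,\mathrm{OPT}$. Contraction does not increase the optimum. Solve or approximate the instance in $H/F$, which has treewidth $O_h(\kappa/\varepsilon)$.

A forest lifts to a solution in $H$ by adding $F$. To lift a tour, take its edge multiset in $H$. In each contracted component that the tour visits, an even number of vertices have odd degree. Add each edge of a spanning tree of that component once or twice, so that all degrees become even. The result is connected and Eulerian, and it contains $T$. The added cost is at most $2w(F)$.

In both cases the final cost is $(1+O(\varepsilon))\mathrm{OPT}$. Rescaling $\varepsilon$ and substituting the treewidth into the running times above completes the proof. ∎

## 8. Remaining gaps

Theorem 1 leaves a factor $\log(2/\varepsilon)$ above the lower bound, and we do not determine the best dependence on $h$. The lower bound of [16] does not cover planar graphs, where a smaller exponent may be possible. We do not know whether the lightness in Theorem 2 can be made polynomial in $1/\varepsilon$.
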